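\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}

\title[Chern classes of matroids and the chromatic polynomial]{Chern classes of matroids and a sharp inequality \\ for the chromatic polynomial of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The proper colorings of a finite graph $G$ with $q$ colors are counted by a polynomial $\chi_G(q)$, whose study goes back to Birkhoff. Read \cite{Read} and Hoggar \cite{Hoggar} predicted that the absolute values of its coefficients are unimodal, and even \emph{log-concave}: the square of each term is at least the product of its two neighbors. Huh \cite{Huh} proved this for the characteristic polynomial of any matroid representable in characteristic zero. The hypothesis was weakened by Huh and Katz \cite{HK} and removed by Adiprasito, Huh, and Katz \cite{AHK}.

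Let $M$ be a loopless matroid of rank $d+1$ on $n$ elements, and expand its characteristic polynomial at $0$ and at $1$:
\[
\chi_M(q)=\sum_{i=0}^{d+1}(-1)^i w_i\, q^{d+1-i}=\sum_{i=0}^{d}(-1)^i h_i\,(q-1)^{d+1-i}.
\]
The $w_i$ are the Whitney numbers of the first kind, and the $h_i$ form the \emph{$h$-vector} of the broken circuit complex. For a connected graph, the $h_i$ are the unsigned coefficients of $\chi_G$ in the basis of chromatic polynomials of trees. The log-concavity of the $w_i$ has been strengthened in two directions.
\begin{enumerate}[(1)]
\item Ardila, Denham, and Huh \cite{ADH} proved that the $h_i$ are log-concave, extending \cite{Huh2}.
\item Dong, Liu, and Mao \cite{DLM} recently proved that the $w_i$ are \emph{ultra-log-concave}, meaning that the $w_i/\binom{n}{i}$ are log-concave.
\end{enumerate}
Both statements were conjectured by Brylawski \cite{Brylawski2}. The second is sharp on uniform matroids. The first is not, since the uniform matroid of nullity $\nu\ge2$ has the strictly log-concave $h$-vector $h_i=\binom{\nu-1+i}{i}$. Brylawski proposed that the $h$-vector too stays log-concave after a binomial normalization, but this fails for a graph with six vertices (Example \ref{chord}). Our purpose is to prove a sharp inequality that does hold. We write $a^+=\max(a,0)$.

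\begin{theorem}\label{main}
For every loopless matroid of rank $d+1$ and every $0<i<d$,
\begin{equation}\label{sharp}
h_i^2-h_{i-1}h_{i+1}\ \ge\ \frac{1}{i}\,h_{i-1}\,(h_{i+1}-h_i)^+.
\end{equation}
Equivalently, the $h$-vector is log-concave and, whenever $h_i>0$,
\begin{equation}\label{ratio}
(i+1)\frac{h_{i+1}}{h_i}\ \le\ i\,\frac{h_i}{h_{i-1}}+1.
\end{equation}
For uniform matroids, \eqref{sharp} is an equality for all $i$.
\end{theorem}

Theorem \ref{A} gives an inequality of this kind for the expansion of $\chi_M(q)/(q-1)$ at any real point $q\le1$. At $q=1$ it is Theorem \ref{main}, and at $q=0$ it yields the theorem of Dong, Liu, and Mao. Thus both results above are contained in one statement. For independence complexes, Theorem \ref{main} also sharpens an inequality of Berget, Spink, and Tseng \cite{BST} on the increasing part of the $h$-vector. See Remark \ref{independence}.

Theorem \ref{B} determines all cases of equality, both in \eqref{sharp} and in the inequality of Ardila, Denham, and Huh. In particular, three consecutive positive entries of an $h$-vector form a geometric progression only when they are equal, and we describe the matroids for which this happens.

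The proofs take place in the Chow ring of $M$, but they use no Hodge theory. We show by deletion and contraction that a certain quadratic form is negative on a hyperplane by a definite amount (Proposition \ref{index}).

Several ingredients come from earlier work. The Chern classes we use are the tautological classes of Berget, Eur, Spink, and Tseng \cite{BEST}. Their relation to the $h$-vector and their deletion--contraction rule go back to L\'opez de Medrano, Rinc\'on, and Shaw \cite{LRS}. The splitting of a divisor class in Lemma \ref{step} is the degree one part of the decomposition of \cite{BHMPW}. The induction was suggested by Knothe's proof of the Brunn--Minkowski inequality \cite{Knothe}, and \eqref{ratio} is a discrete relative of the log-concavity under dilation studied in \cite{CFM}. Other elementary arguments in this area have recently appeared: see \cite{ZD} for chromatic coefficients, and \cite{NBC} for an inductive proof that a related quadratic form is semidefinite.

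\section{Preliminaries}

\subsection{The $h$-vector of a matroid}

Throughout, $M$ is a loopless matroid of rank $d+1\ge1$ on a set $E$, and $\kappa(M)$ is its number of connected components. A subset $F$ is \emph{connected} if $M|F$ is. It is convenient to index the $h$-vector from both ends:
\[
H_M(y)=(-1)^{d+1}\frac{\chi_M(1-y)}{y}=\sum_i h_i(M)\,y^{d-i}=\sum_k t_k(M)\,y^k.
\]
We use the following classical facts \cite{Bjorner,Brylawski1,Crapo}.
\begin{enumerate}[(H1)]
\item $H_M$ is unchanged by simplification, and $H_M=y^d$ if $M$ is Boolean. If $M$ is simple and $e$ is not a coloop, then $H_M=H_{M\setminus e}+H_{M/e}$.
\item The $t_k(M)$ are nonnegative, and $t_k(M)>0$ iff $\kappa(M)-1\le k\le d$.
\item $w_j$ counts the $j$-element sets containing no broken circuit. Hence the circuits with at most $i+2$ elements determine $w_0,\ldots,w_{i+1}$. Moreover,
\[
\sum_j h_jz^j=\sum_j w_j\,z^j(1-z)^{d+1-j}.
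\]
\end{enumerate}

\subsection{Chow rings and Chern classes}

Let $S(M)$ be the real polynomial ring with one variable $x_F$ for each nonempty flat $F$, including $F=E$, modulo the products $x_Fx_G$ with $F$ and $G$ incomparable. The \emph{Chow ring} $A(M)$ is the quotient of $S(M)$ by the linear forms $\sum_{F\ni e}x_F$ for $e\in E$ \cite{FY}. For a real function $\phi$ on the subsets of $E$ with $\phi(\varnothing)=0$, put
\[
[\phi]=\sum_F\phi(F)\,x_F\in A^1(M).
\]
We also put $\alpha=-x_E$ and $\gamma=\sum_Fx_F$. For any $e\in E$, the class $\alpha$ is the sum of the $x_F$ over the proper flats containing $e$, and $\gamma$ is the sum over the flats not containing $e$. We need three standard properties. See \cite{AHK} and \cite[Sections 2 and 3]{BHMPW}.
\begin{enumerate}[A.]
\item $A^j(M)=0$ for $j>d$, and $A^d(M)$ has basis $\alpha^d$. We write $\int_M$ for the linear functional on $A(M)$ that vanishes in degrees other than $d$ and sends $\alpha^d$ to $1$.
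\item For each nonempty proper flat $F$ there is a homomorphism of algebras $\varphi_F:A(M)\to A(M|F)\otimes A(M/F)$ with
\[
\varphi_F[\phi]=[\phi|_F]\otimes1+1\otimes[\phi(F\cup\cdot)-\phi(F)],
\]
and it satisfies $\int_Mx_F\,\xi=\big(\int_{M|F}\otimes\int_{M/F}\big)\varphi_F(\xi)$. In particular,
\[
\varphi_F(\alpha)=1\otimes\alpha,\qquad \varphi_F(x_F)=-\alpha\otimes1-1\otimes\gamma.
\]
\item If $|E|\ge2$ and $e\in E$, there is a homomorphism $\theta:A(M\setminus e)\to A(M)$ with $\theta[\phi]=[\phi(\cdot\setminus e)]$. If $e$ is not a coloop, then $\theta(\alpha)=\alpha$, and therefore $\int_M\theta(\xi)=\int_{M\setminus e}\xi$.
\end{enumerate}

\begin{definition}
For any matroid $N$ on $E$, possibly with loops, set
\[
c(N)=\prod_{j\ge1}\big(1+[\mathbf 1_{\rk_N\ge j}]\big)\in A(M),
\]
where $\mathbf 1_{\rk_N\ge j}$ is the indicator function of the sets of rank at least $j$ in $N$.
\end{definition}

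This is the total Chern class of the dual tautological subbundle of $N$ \cite{BEST}, but only the formula will be used. Note that $A(M)$, $\int_M$, $\alpha$, $\gamma$, and $c(M)$ are unchanged by simplification.

\section{The main results}

\subsection{Log-concavity of characteristic polynomials}

For a real number $s\ge0$, define $h_i(s)$ by
\[
H_M(y+s)=\sum_{i=0}^d h_i(s)\,y^{d-i}.
\]
These are the unsigned Taylor coefficients of $\chi_M(q)/(q-1)$ at $q=1-s$. We have $h_i(0)=h_i$. For a complex hyperplane arrangement, the $h_i(1)$ are the Milnor numbers $\mu^i$ of \cite{Huh}.

\begin{theorem}\label{A}
Let $s\ge0$ and $\sigma=\max(1,s)$. For every loopless matroid of rank $d+1$ and every $0<i<d$,
\[
h_i(s)^2-h_{i-1}(s)h_{i+1}(s)\ \ge\ \frac1i\,h_{i-1}(s)\,g^+,
\]
where $g=h_{i+1}(s)+(2s-\sigma)\,h_i(s)+s(s-\sigma)\,h_{i-1}(s)$.
\end{theorem}

The case $s=0$ is \eqref{sharp}. The last sentence of Theorem \ref{main} follows from the relation $ih_i=(\nu-1+i)h_{i-1}$ for the uniform matroid of nullity $\nu$.

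\begin{corollary}\label{ULC}
For $s\ge1$ and $0<i<d$,
\[
(i+1)\frac{h_{i+1}(s)}{h_i(s)}\ \le\ i\,\frac{h_i(s)}{h_{i-1}(s)}-s,
\]
with equality for Boolean matroids. In particular, as first shown in \cite{DLM}, the sequence $w_i/\binom ni$ is log-concave.
\end{corollary}

\begin{proof}
Here $g=h_{i+1}(s)+sh_i(s)$, which gives the inequality. A Boolean matroid has $h_i(s)=\binom dis^i$. The $w_i$ are the numbers $h_i(1)$ of the direct sum of $M$ with a coloop, so the ratios $\rho_i=iw_i/w_{i-1}$ satisfy $\rho_{i+1}\le\rho_i-1$. Since $\rho_1\le n$, we get $\rho_i\le n-i+1$, and hence $\rho_{i+1}\le\rho_i\,(n-i)/(n-i+1)$.
\end{proof}

\begin{example}
The bound $s\ge1$ cannot be lowered. A circuit has $H_M=1+y+\cdots+y^d$. For fixed $k$ and $0\le s<1$, the number $h_{d-k}(s)$ converges exponentially fast to $(1-s)^{-k-1}$ as $d\to\infty$. Thus, for large $d$, not even $i!\,h_i(s)$ is log-concave.
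\end{example}

\begin{example}
Theorem \ref{main} is not a numerical consequence of the two earlier results. The sequence $h=(1,4,8,15,1)$ is log-concave, and the corresponding sequence $w=(1,9,34,73,76,29)$ is ultra-log-concave with $n=9$. But \eqref{sharp} for $i=2$ would say $4\ge14$.
\end{example}

\begin{example}\label{chord}
Glue a triangle and a pentagon along an edge. The resulting graph has nullity $\nu=2$ and $h$-vector $(1,2,2,2,1)$. Brylawski's stronger conjecture, recorded in \cite[Section 1.3]{ADH}, asserts log-concavity after division by consecutive binomial coefficients with lower index $\nu-1$. For $\nu=2$ these form a nonconstant arithmetic progression. The three equal entries therefore violate the conjecture, from whichever end the vector is indexed.
\end{example}

What survives of that conjecture is unimodality, for all real values of the parameter.

\begin{corollary}
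For every real $a>0$, the sequence $h_i\big/\binom{a-1+i}{i}$ is unimodal.
\end{corollary}

\begin{proof}
On the support of the $h$-vector, the sequence increases from $i-1$ to $i$ iff $ih_i/h_{i-1}-i>a-1$. The left side is nonincreasing in $i$ by \eqref{ratio}.
\end{proof}

\begin{remark}\label{independence}
The independence complex of a matroid of nullity $\nu$ is the reduced broken circuit complex of another matroid \cite[Theorem 4.2]{Brylawski1}, so its $h$-vector satisfies \eqref{sharp}. For such $h$-vectors, \cite[Theorem 10.1]{BST} states that
\[
(\nu-1)(h_i^2-h_{i-1}h_{i+1})\ge(h_i-h_{i-1})(h_{i+1}-h_i).
\]
When $h_{i+1}>h_i$, this follows from \eqref{sharp}, because \eqref{ratio} and $h_1\le\nu$ give the bound $i(h_i-h_{i-1})\le(\nu-1)h_{i-1}$.
\end{remark}

\subsection{The cases of equality}

We may assume that $M$ is simple. With $i$ fixed, call a circuit \emph{short} if it has at most $i+2$ elements.

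\begin{theorem}\label{B}
Let $M$ be a simple matroid of rank $d+1$, let $0<i<d$, and suppose $h_i>0$.
\begin{enumerate}[1.]
\item If $h_{i+1}>h_i$, then \eqref{sharp} is an equality iff $M$ has no short circuit.
\item The following are equivalent.
\begin{enumerate}[(a)]
\item $h_i^2=h_{i-1}h_{i+1}$.
\item $h_{i-1}=h_i=h_{i+1}$.
\item There is a partition $E=E_1\sqcup\cdots\sqcup E_p$ into nonempty blocks such that each short circuit lies in one block,
\[
\rk E_1+\cdots+\rk E_p=d+2,\qquad\text{and}\qquad p\ge d+3-i.
\]
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{example}
In Example \ref{chord}, condition (c) holds for $i=2$, the blocks being the triangle and the four remaining edges. For another instance, truncate the direct sum of $p\ge4$ triangles to rank $2p-1$. The blocks are the triangles, and $h_j=2^p$ for $p\le j\le2p-2$.
\end{example}

\begin{example}
Where $h_{i+1}<h_i$, Theorem \ref{B} gives strict log-concavity, but we do not claim an optimal lower bound for $h_i^2-h_{i-1}h_{i+1}$. The natural candidate, \eqref{ratio} for the reversed $h$-vector, is false. The wheel with $m$ spokes has $t_0=m-1$, $t_1=\binom m2$, and $t_2=\binom m3$, so $2t_2/t_1>t_1/t_0+1$ for $m\ge15$.
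\end{example}

\section{Chern classes and log-concavity}

\subsection{Deletion and contraction}

For a matroid $N$ on $E$ and $e\in E$, let $N_e$ be the matroid on $E$ obtained by turning $e$ into a loop. Put $D_{N,e}=[\rk_N-\rk_{N_e}]$. This is the sum of the $x_F$ over the flats $F$ of $M$ such that $e$ is a coloop of $N|F$.

\begin{lemma}\label{Chern}
Let $N$ be any matroid on $E$.
\begin{enumerate}[1.]
\item For each nonempty proper flat $F$ of $M$, we have $\varphi_F\,c(N)=c(N|F)\otimes c(N/F)$. Consequently,
\begin{equation}\label{product}
\int_Mx_F\,c(N)\,\alpha^j=\int_{M|F}c(N|F)\cdot\int_{M/F}c(N/F)\,\alpha^j.
\end{equation}
\item $c(N_e)=(1-D_{N,e})\,c(N)$. If $e$ is a coloop of $N$, then $c(N_e)=c(N)$.
\item $\int_Mc(N)\,\alpha^j\ge0$ for all $j\ge0$. Hence the numbers \eqref{product} are nonnegative.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $r=\rk_NF$. The map $\varphi_F$ sends $[\mathbf 1_{\rk_N\ge j}]$ to $[\mathbf 1_{\rk_{N|F}\ge j}]\otimes1$ if $j\le r$, and to $1\otimes[\mathbf 1_{\rk_{N/F}\ge j-r}]$ if $j>r$.

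2. Put $L=\sum_{F\ni e}x_F$. We show that the identity
\[
(1+L)\,c(N_e)=(1+L-D_{N,e})\,c(N)
\]
holds already in $S(M)$. It is enough to check it after setting to zero all variables outside a maximal chain $\varnothing=F_0\subsetneq F_1\subsetneq\cdots\subsetneq F_{d+1}=E$. Put $u_j=x_{F_j}+\cdots+x_{F_{d+1}}$ and $u_{d+2}=0$. Then $c(N)$ becomes
\[
\prod_{j=1}^{d+1}(1+u_j)^{\rk_NF_j-\rk_NF_{j-1}},
\]
and similarly for $N_e$. Let $a$ be the first index with $e\in F_a$. By submodularity, there is a $b$ with $a\le b\le d+2$ such that $\rk_NF_j-\rk_{N_e}F_j$ equals $1$ for $a\le j<b$ and $0$ otherwise. Therefore $(1+u_a)\,c(N_e)=(1+u_b)\,c(N)$ on the chain. This is the desired identity, as $L$ becomes $u_a$ and $D_{N,e}$ becomes $u_a-u_b$. Finally, $L=0$ in $A(M)$, and $D_{N,e}=L$ if $e$ is a coloop of $N$.

3. Induct on $|E|$, and then on the number of nonloops of $N$. If there are none, then $c(N)=1$. Otherwise let $e$ be a nonloop. If $e$ is a coloop, then $c(N)=c(N_e)$. If not, then $c(N)=c(N_e)+D_{N,e}\,c(N)$, where $D_{N,e}$ is a sum of classes $x_F$ with $F\ne E$, and \eqref{product} completes the induction.
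\end{proof}

Suppose now that $M$ is simple and $e$ is not a coloop. Write $M'=M\setminus e$ and $M''=M/e$. These are loopless matroids on $E\setminus e$, of ranks $d+1$ and $d$. Since $A(M|\{e\})=\mathbb R$, there is a homomorphism
\[
A(M')\longrightarrow A(M''),\qquad\xi\longmapsto\overline\xi=\varphi_{\{e\}}\,\theta(\xi),
\]
which sends $[\phi]$ to $[\phi]$ and $\alpha$ to $\alpha$. Let $\mathscr S$ be the set of flats $F\supsetneq\{e\}$ such that $e$ is a coloop of $M|F$. All of them are proper and disconnected. Let $\psi$ be the indicator function of the subsets of $E\setminus e$ whose closure in $M$ contains $e$, and put $D=-[\psi]\in A^1(M')$. From $\sum_{F\ni e}x_F=0$ we obtain
\begin{equation}\label{D}
\theta(D)=D_{M,e}=x_{\{e\}}+\sum_{F\in\mathscr S}x_F.
\end{equation}
Furthermore,
\begin{equation}\label{U}
\overline D=\alpha-U,\qquad U=\sum_Gx_G,
\end{equation}
where $G$ runs over the proper flats of $M''$ with $e\in\cl_M(G)$.

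\begin{lemma}\label{DC}
For every $\xi\in A(M')$, the following hold.
\begin{enumerate}[1.]
\item $\int_Mx_F\,c(M)\,\theta(\xi)=0$ for all $F\in\mathscr S$.
\item $\int_Mc(M)\,\theta(\xi)=\int_{M'}c(M')\,\xi+\int_{M''}c(M'')\,\overline\xi$.
\item $\int_{M'}c(M')\,D\,\xi=\int_{M''}c(M'')\,(1-\overline D)\,\overline\xi=\int_{M''}c(M')\,\overline\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $F\in\mathscr S$, let $R$ be the image of $\theta:A(M|(F\setminus e))\to A(M|F)$. The formulas in Properties B and C show that $\varphi_F\theta(\xi)\in R\otimes A(M/F)$. Since $e$ is a coloop of $M|F$, Lemma \ref{Chern} gives $c(M|F)=c((M|F)_e)\in R$. But $M|(F\setminus e)$ has rank $\rk F-1$, so $R$ is zero in degree $\rk F-1$, and $\int_{M|F}$ vanishes on $R$. This proves the first assertion. Together with \eqref{D}, it gives
\begin{equation}\label{restrict}
\int_Mc(M)\,\theta(D\xi)=\int_{M''}c(M'')\,\overline\xi.
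\end{equation}
By Lemma \ref{Chern}, we also have
\begin{equation}\label{pull}
\theta\big(c(M')\big)=c(M_e)=c(M)\,\theta(1-D).
\end{equation}
Multiply \eqref{pull} by $\theta(\xi)$, integrate, and use \eqref{restrict} to get the second assertion. Multiplying by $\theta(D\xi)$ instead gives the first equality of the third. Its last equality follows by applying $\varphi_{\{e\}}$ to \eqref{pull}.
\end{proof}

\begin{lemma}\label{degrees}
For every loopless matroid $M$ and every $j\ge0$, the following hold.
\begin{enumerate}[1.]
\item $\int_Mc(M)\,\alpha^j=t_j(M)$, and $\int_Mx_F\,c(M)\,\alpha^j=t_0(M|F)\,t_j(M/F)$ for each nonempty proper flat $F$.
\item $\int_Mc(M)\,\gamma\,\alpha^j=(d-j)\,t_j(M)+(j+1)\,t_{j+1}(M)$.
\item If $\eta$ is a linear combination of classes $x_F$ with $F$ proper and disconnected, then $\int_Mc(M)\,\alpha^j\eta=0$ and $\int_Mc(M)\,\alpha^j\eta^2\le0$.
\end{enumerate}
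\end{lemma}

\begin{proof}
1. If $M$ is Boolean, then $c(M)=1$ by Lemma \ref{Chern}. The first formula follows in general by induction from (H1) and Lemma \ref{DC}. The second is then \eqref{product}.

2. If $M$ is Boolean, write $\gamma=\sum_{F\not\ni e}x_F$. Only the $d$ singletons contribute, so both sides equal $d$ for $j=d-1$ and vanish otherwise. If $M$ is simple and $e$ is not a coloop, then $\gamma=\theta(\gamma)+x_{\{e\}}$ and $\overline\gamma=\gamma$. By Lemma \ref{DC}, the left side for $M$ is the sum of the left sides for $M'$ and $M''$, plus $t_j(M'')$. By (H1), the right side obeys the same recursion.

3. For disconnected $F$ we have $\int_{M|F}c(M|F)=t_0(M|F)=0$. It follows that $\int_Mx_F\,c(M)\,\alpha^j\xi=0$ whenever $\varphi_F(\xi)\in1\otimes A(M/F)$. This covers $\xi=1$ and $\xi=x_G$ with $G\supsetneq F$. Thus only the square terms of $\eta^2$ contribute, and the formula for $\varphi_F(x_F)$ gives
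\[
\int_Mc(M)\,\alpha^jx_F^2=-t_1(M|F)\,t_j(M/F)\le0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{A}}

Fix a real number $s\ge0$ and an integer $k\ge0$, and put $\sigma=\max(1,s)$. In the Chow ring of any matroid, set
\[
\delta=1-s\alpha,\qquad\omega=\alpha^k\,\delta^{-k-3}.
\]
Since $\alpha$ is nilpotent, $\omega$ is a polynomial in $\alpha$ with nonnegative coefficients. On the space $V(M)=A^0(M)\oplus A^1(M)$, consider the symmetric bilinear form
\[
Q(u,v)=\int_Mc(M)\,\omega\,uv.
\]
We write $v_0\in\mathbb R$ for the constant term of $v$, and we put $i=d-k-1$. Lemma \ref{degrees} gives $\int_Mc(M)\,\alpha^j\delta^{-j-1}=\sum_l\binom ljs^{l-j}t_l=h_{d-j}(s)$, so that
\[
Q(\alpha,\alpha)=h_{i-1}(s),\qquad Q(\alpha,\delta)=h_i(s),\qquad Q(\delta,\delta)=h_{i+1}(s).
\]
As $1=\delta+s\alpha$, the number $g$ of Theorem \ref{A} is
\[
g=Q(1,1-\sigma\alpha).
\]

When $M$ is simple and $e$ is not a coloop, let $Q',g'$ and $Q'',g''$ be defined in the same way for $M'$ and $M''$, with the same $s$ and $k$. The index attached to $M'$ is then $i$, and the index attached to $M''$ is $i-1$. Lemma \ref{DC} shows that
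\begin{equation}\label{additive}
Q\big(\theta(u),\theta(v)\big)=Q'(u,v)+Q''(\overline u,\overline v),\qquad g=g'+g''.
\end{equation}
It also provides three expressions for a single linear functional on $V(M')$:
\begin{equation}\label{ell}
\ell(u):=Q'(u,D)=Q''(\overline u,1-\overline D)=\int_{M''}c(M')\,\omega\,\overline u.
\end{equation}
The last expression and Lemma \ref{Chern} give $\ell(1)\ge0$. The middle one and \eqref{U} give
\begin{equation}\label{excess}
\ell(1)-g''=(\sigma-1)\,Q''(1,\alpha)+Q''(1,U),
\end{equation}
which is nonnegative by the same lemma. Therefore
\begin{equation}\label{capacity}
\ell(1)\ge(g'')^+.
\end{equation}

One may picture $Q$ as the intersection form of a surface that degenerates into two components, and $\ell$ as the degree on their common curve. The parameter $\tau$ below then twists a divisor by one of the components.

\begin{lemma}\label{step}
Suppose that $M$ is simple, $e$ is not a coloop, and $\ell(\alpha)>0$. Let $v\in V(M)$ satisfy $Q(v,\alpha)=0$. Then there are $\tau\in\mathbb R$, $v'\in V(M')$, and $v''\in V(M'')$ such that
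\[
v'_0=v_0,\qquad v''_0=v_0-\tau,\qquad Q'(v',\alpha)=Q''(v'',\alpha)=0,
\]
and
\[
Q(v,v)\le Q'(v',v')+Q''(v'',v'')-\ell(1)\,\tau^2.
\]
If $i=1$, then $\tau=v_0$ and $Q''(v'',v'')=0$.
\end{lemma}

\begin{proof}
Write $v=v_0+[\phi]$. Using the relation $\sum_{F\ni e}x_F=0$, we may assume $\phi(\{e\})=0$. Put $u=v_0+[\phi\circ\cl_M]\in V(M')$. A flat $F$ equals $\cl_M(F\setminus e)$ unless $F=\{e\}$ or $F\in\mathscr S$. Hence $\eta=v-\theta(u)$ is a linear combination of the $x_F$ with $F\in\mathscr S$. By Lemma \ref{DC}, $\eta$ is orthogonal to $\theta(u)$ and to $\alpha$. By Lemma \ref{degrees}, $Q(\eta,\eta)\le0$. So \eqref{additive} gives
\[
Q(v,v)\le Q'(u,u)+Q''(\overline u,\overline u),\qquad Q'(u,\alpha)+Q''(\overline u,\alpha)=0.
\]
Define
\[
\tau=-\frac{Q'(u,\alpha)}{\ell(\alpha)},\qquad v'=u+\tau D,\qquad v''=\overline u-\tau(1-\overline D).
\]
By \eqref{ell}, both $v'$ and $v''$ are orthogonal to $\alpha$, and
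\begin{align*}
Q'(v',v')&=Q'(u,u)+2\tau\,\ell(u)+\tau^2\,\ell(D),\\
Q''(v'',v'')&=Q''(\overline u,\overline u)-2\tau\,\ell(u)+\tau^2\,\ell(1-D).
\end{align*}
Adding the two lines proves the inequality. If $i=1$, then the top degree of $A(M'')$ is $k+1$. In this case $v''_0=Q''(v'',\alpha)=0$, and $Q''(v'',v'')$ vanishes for degree reasons.
\end{proof}

\begin{proposition}\label{index}
Suppose that $i\ge1$ and that the functional $Q(\cdot,\alpha)$ on $V(M)$ is nonzero. Then every $v\in V(M)$ with $Q(v,\alpha)=0$ satisfies
\[
Q(v,v)\le-\frac{g^+}{i}\,v_0^2.
\]
\end{proposition}

\begin{proof}
First let $s>0$. Then $Q(\alpha,\alpha)=h_{i-1}(s)>0$, so the hypothesis on $Q(\cdot,\alpha)$ is automatic. We induct on $|E|$, and we may assume that $M$ is simple.

\vspace{2mm}

\noindent 1. Suppose $M$ is Boolean. After eliminating the $x_{\{e\}}$ by the linear relations, we can write $v=v_0\delta+b\alpha+\eta$, with $b\in\mathbb R$ and $\eta$ as in Lemma \ref{degrees}. That lemma gives $b=-v_0h_i(s)/h_{i-1}(s)$ and
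\[
-Q(v,v)\ge\Big(\frac{h_i(s)^2}{h_{i-1}(s)}-h_{i+1}(s)\Big)v_0^2=\frac{h_{i+1}(s)+sh_i(s)}{i}\,v_0^2,
\]
where we used $h_j(s)=\binom djs^j$. The last numerator is at least $g^+$, because $s\le\sigma$.

\vspace{2mm}

\noindent 2. Otherwise, choose an element $e$ that is not a coloop. Expand $\ell(\alpha)=\int_{M''}c(M')\,\omega\alpha$ in powers of $\alpha$. Every term is nonnegative by Lemma \ref{Chern}, and the term with $\alpha^{d-1}$ is positive because $s>0$ and $k+1\le d-1$. Thus Lemma \ref{step} applies. If $i\ge2$, the induction hypothesis gives
\begin{equation}\label{three}
-Q(v,v)\ge\frac{(g')^+}{i}\,v_0^2+\frac{(g'')^+}{i-1}\,(v_0-\tau)^2+\ell(1)\,\tau^2.
\end{equation}
If $i=1$, the same holds with the middle term omitted and with $\tau=v_0$. For $i\ge2$, the Cauchy--Schwarz inequality gives
\[
\frac{(v_0-\tau)^2}{i-1}+\tau^2\ge\frac{v_0^2}{i}.
\]
In either case, \eqref{capacity} and \eqref{additive} now yield
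\[
-Q(v,v)\ge\frac{(g')^++(g'')^+}{i}\,v_0^2\ge\frac{g^+}{i}\,v_0^2.
\]

\vspace{2mm}

\noindent 3. It remains to treat $s=0$. Write $Q_s$ for the form with parameter $s$, and choose $u$ with $Q_0(u,\alpha)\ne0$. For small $s>0$, apply the case already proved to
\[
v-\frac{Q_s(v,\alpha)}{Q_s(u,\alpha)}\,u.
\]
This vector tends to $v$ as $s\to0$, and $Q_s$ and $g$ are continuous in $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $k=d-i-1$. There is nothing to prove if $h_{i-1}(s)=0$. Otherwise, apply Proposition \ref{index} to $v=\delta-\big(h_i(s)/h_{i-1}(s)\big)\alpha$. This vector has $v_0=1$, $Q(v,\alpha)=0$, and $Q(v,v)=h_{i+1}(s)-h_i(s)^2/h_{i-1}(s)$.
\end{proof}

\section{The cases of equality}

\subsection{Proof of Theorem \ref{B}}

In this section $s=0$, the matroid $M$ is simple, $0<i<d$, and $h_i>0$. Then $h_{i-1}>0$ by (H2). Put
\[
k=d-i-1,\qquad\lambda=h_i/h_{i-1},\qquad v=1-\lambda\alpha.
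\]
We have $Q(v,\alpha)=0$, and \eqref{sharp} is an equality iff $Q(v,v)=-g^+/i$.

\begin{lemma}\label{kernel}
Suppose that \eqref{sharp} is an equality.
\begin{enumerate}[1.]
\item $Q(v,\xi)=0$ for every $\xi\in A^1(M)$.
\item Every nonempty connected flat $F$ of rank at most $i+1$ satisfies
\[
t_k(M/F)=\lambda\,t_{k+1}(M/F)>0.
\]
In particular, $h_i(M/e)=\lambda\,h_{i-1}(M/e)>0$ for every $e\in E$.
\item No circuit has exactly $i+2$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
1. By Proposition \ref{index}, the form $\widetilde Q(u,u')=Q(u,u')+g^+u_0u'_0/i$ is negative semidefinite on the hyperplane orthogonal to $\alpha$. The vector $v$ is isotropic for $\widetilde Q$ and lies in this hyperplane, so it is $\widetilde Q$-orthogonal to the hyperplane. It is also orthogonal to $\alpha$, which spans a complement since $Q(\alpha,\alpha)>0$. Hence $\widetilde Q(v,\cdot)=0$, and this functional agrees with $Q(v,\cdot)$ on $A^1(M)$.

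2. Let $F$ be any nonempty proper connected flat. Then $t_0(M|F)>0$, and the case $\xi=x_F$ gives $t_k(M/F)=\lambda\,t_{k+1}(M/F)$. By (H2), this rules out $\kappa(M/F)=k+2$. We claim that $\kappa(M/F)\le k+1$.

Let $B$ be the component of $M$ containing $F$. If $F\ne B$, choose a component $K$ of $M/F$ inside $B$. Then $F\cup K$ is a flat, and $\kappa(M/(F\cup K))=\kappa(M/F)-1$. This flat is connected. Indeed, a component of $M|(F\cup K)$ missing $F$ would be a separator of $(M/F)|K$, and so would equal $K$. We would then have
\[
\rk K=\rk(F\cup K)-\rk F=\rk E-\rk(E\setminus K),
\]
making $K\subsetneq B$ a separator of $M$, which is impossible. We can therefore pass from $F$ to $B$ through connected flats, lowering $\kappa(M/F)$ by one at each step. Equality in \eqref{sharp} forces $t_k(M)=h_{i+1}>0$, so the final value is $\kappa(M)-1\le k$. Since the value $k+2$ never occurs, the claim follows. If $\rk F\le i+1$, then $M/F$ has rank at least $k+1$, and (H2) gives $t_k(M/F)>0$.

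3. The closure $F$ of such a circuit would be connected of rank $i+1$. Then $M/F$ would have rank $k+1$ and $t_{k+1}(M/F)=0$, contrary to the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
1. Assume $h_{i+1}>h_i$. If there is no short circuit, then (H3) gives $h_j=\binom{\nu-1+j}{j}$ for $j\le i+1$, where $\nu$ is the nullity. So \eqref{sharp} is an equality.

Conversely, suppose that \eqref{sharp} is an equality and that $C$ is a short circuit. Choose $e\in C$. Log-concavity gives $\lambda>1$, so by Lemma \ref{kernel},
\[
g''=h_i(M'')-h_{i-1}(M'')>0.
\]
By log-concavity again, $h_{i-1}(M'')>h_{i-2}(M'')$, where $h_{-1}=0$. Therefore
\[
\ell(\alpha)=Q''(\alpha,1-\alpha+U)\ge h_{i-1}(M'')-h_{i-2}(M'')>0.
\]
Thus Lemma \ref{step} applies to $v$. By \eqref{ell}, the functionals $Q'(\cdot,\alpha)$ and $Q''(\cdot,\alpha)$ are nonzero, so Proposition \ref{index} gives \eqref{three} with $v_0=1$.

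Let $F=\cl(C)$ and $G=F\setminus e$. The matroid $M''|G$ is loopless and has the spanning circuit $C\setminus e$, so it is connected. The class $x_G$ is a summand of $U$. By \eqref{excess} and Lemma \ref{kernel},
\[
\ell(1)-g''\ge t_0(M''|G)\,t_k(M/F)>0.
\]
It follows that the terms after the first on the right of \eqref{three} add up to more than $g''/i$. This comes from $\ell(1)>g''$ if $\tau\ne0$, and from $g''/(i-1)>g''/i$ if $\tau=0$. Hence $-Q(v,v)>g^+/i$, a contradiction.

\vspace{2mm}

\noindent 2. Clearly (b) implies (a). If (a) holds, then both sides of \eqref{sharp} vanish and $h_{i+1}=\lambda h_i$. Lemmas \ref{kernel} and \ref{degrees} give
\[
0=Q(v,\gamma)=(i+1)h_{i+1}+(k+1)h_i-\lambda\big(ih_i+(k+2)h_{i-1}\big)=h_{i+1}-h_i.
\]
So $\lambda=1$, which is (b).

To compare (b) and (c), consider any partition $E=E_1\sqcup\cdots\sqcup E_p$ in which each short circuit lies in one block. Put
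\[
N=(M|E_1)\oplus\cdots\oplus(M|E_p),\qquad m=\rk N-\rk M\ge0.
\]
The matroids $M$ and $N$ have the same short circuits, so (H3) gives
\begin{equation}\label{series}
\sum_j\big(h_j(M)-h_{j-1}(M)\big)z^j\equiv(1-z)^{1-m}\sum_jh_j(N)\,z^j\pmod{z^{i+2}}.
\end{equation}
Under (c) we have $m=1$, and $h_j(N)=0$ for $j>d+2-p$ by (H2). In particular $h_i(N)=h_{i+1}(N)=0$, and (b) follows.

Now assume (b), and take the finest such partition. Its blocks are connected, so $\kappa(N)=p$. The coefficient of $z^i$ in \eqref{series} is zero, which excludes $m\ge2$. If $m=1$, it gives $h_i(N)=0$, so $p\ge d+3-i$ by (H2), and (c) holds. It remains to exclude $m=0$, which we do by induction on $i$.

Suppose $m=0$. Then $M=N$. Since $h_i>0$, the matroid is not Boolean, so some block has more than one element and short circuits exist. By Lemma \ref{kernel}, they have at most $i+1$ elements. As $M$ is simple, this is a contradiction for $i=1$. Let $i\ge2$.

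Call a short circuit $C$ \emph{unsplit} if $C\setminus f$ is connected in $M/f$ for every $f\in E$. The condition can fail only for $f\in\cl(C)\setminus C$. In that case $(M/f)|C$ has nullity two and no coloops, so if it is disconnected, it is the direct sum of two circuits $K_1$ and $K_2$, each with at least two elements. Then $K_1\cup f$ and $K_2\cup f$ are intersecting circuits of $M$ that cover $C$ and are smaller than $C$. Consequently, the blocks are the components of the graph on $E$ that joins two elements when they lie on a common unsplit short circuit.

In a component of this graph with more than one vertex, choose a vertex $e$ whose removal leaves the component connected. For each unsplit short circuit $C$, the set $C\setminus e$ is connected in $M''=M/e$ and has at most $i+1$ elements. So any two of its elements lie on a circuit of $M''$ with at most $i+1$ elements. Hence the finest partition for $M''$ and the index $i-1$ consists of the sets $E_j\setminus e$, and $M''$ is the direct sum of its restrictions to these sets. In other words, $M''$ has $m=0$ for the index $i-1$, and the same is true of its simplification.

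We finish by showing that $M''$ satisfies (b) for the index $i-1$. Lemma \ref{kernel} gives $h_i(M'')=h_{i-1}(M'')>0$. Writing $\alpha$ as the sum of the $x_F$ over the proper flats containing $e$, we get from Lemma \ref{degrees}
\[
h_i(M)=\sum_{e\in F\ne E}t_0(M|F)\,t_k(M/F).
\]
The flat $\{e\}$ contributes $h_i(M'')$. By Lemma \ref{kernel}, the closure of a short circuit through $e$ contributes another positive term. Thus $h_i(M)>h_i(M'')$, and (H1) gives $h_{i+1}(M')=h_i(M')>0$. By log-concavity,
\[
h_{i-1}(M')\le h_i(M'),\qquad h_{i-2}(M'')\le h_{i-1}(M'').
\]
The left sides add up to $h_{i-1}(M)$ and the right sides to $h_i(M)$, so both are equalities. Therefore $h_{i-2}(M'')=h_{i-1}(M'')=h_i(M'')>0$. This contradicts the induction hypothesis for the simplification of $M''$.
\end{proof}

\end{document}
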